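\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Limits of embedded minimal surfaces]{Embedded minimal surfaces with genus at most linear in area converge to stable laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
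We prove that closed embedded minimal surfaces in a closed $3$-manifold, with areas tending to infinity and genera growing at most linearly in the area, converge after normalization to a smooth measured lamination with stable leaves. Consequently the Choi--Wang bound on area in terms of genus holds in every closed $3$-manifold that contains no stable minimal surface conformally covered by the sphere or the plane. If the genus grows quadratically, the limit can be a contact structure.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M_n$ be a sequence of closed, embedded minimal surfaces in a closed Riemannian $3$-manifold $N$. If the areas and the genera are bounded, then a subsequence converges smoothly, possibly with multiplicity, away from finitely many points \cite{An,W87}. If the areas tend to infinity, the curvatures can blow up on much larger sets, and the basic problem is to describe the limits. Colding and Minicozzi showed that sequences of disks converge to laminations away from a singular set \cite{CM4}, and Meeks \cite{Me} and White \cite{W15} showed that this set lies in $C^1$ curves perpendicular to the leaves. That theory, and its extensions in \cite{CM5,MPR}, require control of the topology that is uniform in $n$. Here we allow the genus to grow as fast as the area.

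A {\bf measured minimal lamination} $(\LL,\mu)$ is a compact lamination of $N$ by smooth minimal surfaces, together with a probability measure whose support is $\LL$ and which, in each flow box, is an integral of the area measures of the plaques. We call a leaf {\bf stable} if its universal cover is stable. We write $\chi$ for Euler characteristic and $K$ for Gauss curvature, and for connected $M$ we put $\genus(M)=1-\chi(M)/2$.

\begin{theorem}\label{Main}
Suppose that $\area(M_n)\to\infty$ and that $\chi(M_n)/\area(M_n)$ is bounded below. After passing to a subsequence, there is a measured minimal lamination $(\LL,\mu)$ of $N$ with the following properties:
\begin{enumerate}
\item The varifolds $M_n/\area(M_n)$ converge to the varifold determined by $\mu$ and the tangent planes of $\LL$.
\item Every leaf of $\LL$ is stable.
\item $\int K\,d\mu\ \ge\ \limsup_n\, 2\pi\chi(M_n)/\area(M_n)$.
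\end{enumerate}
\end{theorem}

No set has to be removed from $N$. The hypotheses do not prevent the curvatures of the $M_n$ from blowing up at every point of $\LL$, yet $\LL$ has bounded curvature. The theorem identifies the obstruction to a linear area bound in an arbitrary metric:

\begin{theorem}\label{AreaBound}
At least one of the following holds:
\begin{enumerate}
\item There is a constant $C$ such that every closed, connected, embedded minimal surface $M\subset N$ satisfies
\[
\area(M)+\int_M|A|^2+\operatorname{index}(M)\le C\,(1+\genus(M)).
\]
\item Some minimal lamination of $N$ has a stable leaf whose universal cover is conformally $\Sph^2$ or $\CC$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Scalar}
If $N$ has positive scalar curvature, then the leaves in Theorem~\ref{Main} are spheres or projective planes. If there are no stable minimal spheres or projective planes, then $\area(M)/(1+\genus(M))\to0$ as $\genus(M)\to\infty$.
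\end{corollary}

The linear area bound was proved by Choi and Wang \cite{CW} when $N$ has positive Ricci curvature, and it follows from the Gauss--Bonnet Theorem when $N$ has negative sectional curvature. Theorem~\ref{AreaBound} needs no curvature hypothesis. Some alternative such as (2) is necessary, because there are manifolds containing embedded minimal surfaces of fixed genus and unbounded area \cite{CM99,CD}.

Marques, Neves and Song \cite{MNS} constructed equidistributed families of minimal surfaces, and Song and Zhou \cite{SZ} constructed sequences that concentrate on stable surfaces. By Theorem~\ref{Main}, concentration on a stable lamination is forced when the genus is $O(\area)$. In particular, such a sequence cannot equidistribute unless $N$ is foliated by minimal surfaces. The closest analogue of Theorem~\ref{Main} that we know is in complex geometry. De Th\'elin \cite{dT} showed that limits of holomorphic curves with genus $O(\area)$ are laminar currents, that is, that they are filled out almost everywhere by disks. Those disks need not have uniform size, whereas ours do.

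If the genus grows faster, the limit need not be tangent to any surface:

\begin{theorem}\label{Contact}
For each $k\ge2$, the round $\Sph^3$ contains an embedded minimal surface $M_k$ of genus $(k-1)^2$ and area $(2\pi+o(1))k$ such that $M_k/\area(M_k)$ converges to the varifold determined by normalized volume and the standard contact planes.
\end{theorem}

The proof of Theorem~\ref{Main} has three steps. The curvature blows up only near $O(\area)$ points, and embeddedness forces the limit to close up smoothly around most of them (\S\S\ref{Points}--\ref{Leaves}). The gaps between sheets give a stability inequality for $\mu$ (\S\ref{Stability}). A version of Pogorelov's argument then eliminates the remaining singularities (\S\ref{Results}).

We have not been able to answer the following questions:
\begin{enumerate}
\item Do assertions (1) and (2) of Theorem~\ref{Main} hold whenever the genus is $o(\area^2)$?
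\item Can the leaf in Theorem~\ref{AreaBound} be taken to be closed?
\end{enumerate}

\section{Blow-up points}\label{Points}

Until \S\ref{Results} we assume the hypotheses of Theorem~\ref{Main}. We scale $N$ so that its sectional curvatures lie in $[-1,1]$. We usually omit the subscript $n$, and we write $a=\area(M)$. Constants $c$ and $C$ do not depend on $n$, and distances in surfaces are intrinsic. Let
\[
\kappa=1+\tfrac12|A|^2 .
\]
Then $|K|\le\kappa$, and $\int_M\kappa\le Ca$ by the Gauss equation and the Gauss--Bonnet Theorem.

\begin{lemma}\label{Net}
There is a set $H\subset M$ of at most $Ca$ points such that $|A|\le 2/d$, where $d$ is the distance to $H$.
\end{lemma}

\begin{proof}
By the small total curvature estimate \cite{CS,An}, there is an $\eps_0>0$ such that $\int_{B(y,s)}\kappa\le\eps_0$ implies $s\le1$ and $|A|(y)\le1/s$. Let $s(y)$ be the largest radius for which that integral equals $\eps_0$. The function $s$ is $1$-Lipschitz. Choose disjoint balls $B(h,s(h))$ one at a time, each with the least possible radius, until no more can be added. Let $H$ be the set of centers. It has at most $\eps_0^{-1}\int\kappa$ points. Each ball $B(y,s(y))$ meets a chosen ball of no greater radius, so $d(y)\le2s(y)$.
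\end{proof}

A {\bf ray} is a maximal unit-speed geodesic that starts in $H$ and minimizes distance to $H$. The rays give polar coordinates $(t,\theta)$ on almost all of $M$, with $t=d$. The area element is $J\,dt\,d\theta$, where $J''=-KJ$, $J(0)=0$ and $J'(0)=1$. Thus
\begin{equation}\label{Jacobi}
J(t)\le t+\int_0^t(t-u)\,\kappa J\,du .
\end{equation}
Integrating over all rays gives
\begin{equation}\label{Tube}
\area\{d\le t\}\le \tfrac12t^2\Big(2\pi\,\#H+\int_M\kappa\Big)\le Ct^2a .
\end{equation}
This holds for the distance to any set of at most $Ca$ points.

Define a measure on $M\setminus H$ by
\[
\lambda=|\Delta\log d|+\kappa\,dA ,
\]
where $\Delta$ is the distributional Laplacian.

\begin{lemma}\label{Mass}
$\lambda(M\setminus H)\le Ca$.
\end{lemma}

\begin{proof}
The absolutely continuous part of $\Delta\log d$ is $(J/t)'\,dt\,d\theta$. Since
\[
(J/t)'=t^{-2}\int_0^tuJ''(u)\,du,
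\]
the integral of $|(J/t)'|$ along a ray is at most that of $|J''|\le\kappa J$. So this part has total variation at most $\int\kappa$. The singular part is nonpositive because $d$ is semiconcave on $M\setminus H$. Finally, the total integral of $\Delta\log d$ over $M\setminus H$ is $-2\pi\,\#H$.
\end{proof}

Let $\hat B(y,r)$ denote a ball in $M\setminus H$ for the conformal metric obtained by dividing lengths by $d$. We say that $y$ is {\bf $\Lambda$-conical} if
\[
0<d(y)\le1/\Lambda\qquad\text{and}\qquad \lambda(\hat B(y,\Lambda))\le1/\Lambda .
\]

\begin{lemma}\label{Sector}
Given $R$, the following holds for all large $\Lambda$. Let $y$ be $\Lambda$-conical, and dilate normal coordinates at $y$ by $1/d(y)$. Then $M$ contains a multi-valued graph, which may close up, over the sector
\[
\{R^{-1}\le|z|\le R,\ |\arg z|\le R\}
\]
of a plane. The point $y$ lies over $z=1$. The $C^2$ norm of the graphing function and the $C^0$ norm of $d-|z|$ are less than $R^{-3}$.
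\end{lemma}

\begin{proof}
Take a sequence of $\Lambda_k$-conical points with $\Lambda_k\to\infty$. By Lemma~\ref{Net}, a subsequence of the dilated pointed surfaces converges smoothly to a surface immersed in $\RR^3$. The limit carries a positive function $d$, and it is complete when lengths are divided by $d$. Since $\lambda$ tends to $0$, the limit is totally geodesic and $\log d$ is harmonic. Also $|\nabla d|=1$, by semiconcavity. So the conformal metric is complete and flat, and in that metric $\log d$ has unit gradient. The universal cover is therefore $\CC$, with $\log d=\operatorname{Re}\xi$ for a linear coordinate $\xi$, and the immersion is $\xi\mapsto e^\xi$ into a plane.
\end{proof}

By Lemma~\ref{Mass}, we may assume that the push-forwards of $\lambda/a$ by $d$ converge to a finite measure on $[0,\infty)$. The mass that this measure gives to $(0,\delta]$ tends to $0$ with $\delta$. So if $\delta_n\to0$ slowly enough, then
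\begin{equation}\label{Quiet}
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ a^{-1}\lambda\{\delta_n^2\le d\le\delta\}=0 .
\end{equation}
Fix such a sequence $\delta_n$. We say that $y$ is {\bf $\Lambda$-good} if it lies on a ray that is $\Lambda$-conical at all times in $[\delta_n,d(y)]$.

\begin{lemma}\label{Good}
For each $\Lambda$,
\[
\limsup_{n\to\infty}\ a^{-1}\area\{y:\ d(y)\le\delta,\ \text{$y$ is not $\Lambda$-good}\}=o(\delta^2)\quad\text{as }\delta\to0 .
\]
\end{lemma}

\begin{proof}
Let $\delta\le1/\Lambda$, and let $E$ be the set of $x$ with $\lambda(\hat B(x,\Lambda+1))>1/\Lambda$. By Lemma~\ref{Net}, these balls have conformal area at most $C_\Lambda$. So Fubini's Theorem gives, for large $n$,
\begin{equation}\label{Fubini}
\int_{E\cap\{\delta_n/2\le d\le\delta\}}d^{-2}\,dA\le C_\Lambda\,\lambda\{\delta_n^2\le d\le C_\Lambda\delta\}.
\end{equation}

Consider a ray that fails to be $\Lambda$-conical at some time in $[\delta_n,\delta]$. Let $t$ be the infimum of such times, and let $T$ be the smaller of $\delta$ and the length of the ray. The piece $[t/2,t]$ of the ray has conformal length $\log2<1$, so it lies in $E$. On that piece $|K|\le Ct^{-2}$, so the equation $J''=-KJ$ gives
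\[
J(t)/t+|J'(t)|\le C\int_{t/2}^tJu^{-2}\,du .
\]
Integrating the equation from $t$ to $T$, we get
\[
\int_t^TJ\,du\le C\delta^2\Big(\int_{t/2}^tJu^{-2}\,du+\int_t^T\kappa J\,du\Big).
\]
The points in question lie on the pieces $[t,T]$. Now integrate over all such rays and use \eqref{Fubini} and \eqref{Quiet}.
\end{proof}

\section{Leaves}\label{Leaves}

An {\bf $\eps$-plaque} of $M$ is an intrinsic disk of radius $c\eps$ centered at a point where $d\ge\eps$. If $c$ is small, it is a graph of small slope, and it satisfies uniform estimates of all orders. After passing to a subsequence, we may assume that:
\begin{itemize}
\item the measures $\mu_n=a^{-1}dA$ converge to a probability measure $\mu$ on $N$;
\item for each $\eps=1/k$, the compact set of $\eps$-plaques of $M_n$ converges in the Hausdorff sense, with respect to the smooth topology on disks.
\end{itemize}
We call the limiting disks {\bf limit plaques}.

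Two embedded minimal disks {\bf cross} if they have a point of transverse intersection. If they meet but do not cross, then they coincide near each common point, by the local structure of intersections of minimal surfaces. Since the $M_n$ are embedded, no two limit plaques cross.

Let $\FF$ be a maximal family of embedded open minimal disks that contains the limit plaques and in which no two disks cross. By maximality, $\FF$ is closed under passing to subdisks and under smooth limits. Let $X\subset N$ be the union of its members. They give $X$ the structure of a surface, in general with uncountably many components. We call the components {\bf leaves}. They are injectively immersed, and they may be incomplete.

For $x\in X$, let $\rho(x)$ be the supremum of the $r\le1$ such that the ball of radius $r$ about $x$ in its leaf is relatively compact in the leaf and satisfies $|A|\le1/r$. Put $\rho=0$ on $N\setminus X$. Then $\rho$ is $1$-Lipschitz along leaves, and each set
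\[
X_\delta=\{\rho\ge\delta\}
\]
is compact. By Lemma~\ref{Net}, limits of points with $d\ge4\delta$ lie in $X_\delta$. Hence $\mu\{\rho<\delta\}\le C\delta^2$ by \eqref{Tube}, and in particular $\mu(X)=1$. We need slightly more.

\begin{lemma}\label{Heal}
Given $Q$, the following holds for all large $\Lambda$. If $\Lambda$-good points $y_n\in M_n$ converge to $y$, and if $d(y_n)\to t>0$, then $\rho(y)\ge Qt$.
\end{lemma}

\begin{proof}
Choose $R$ large and then $\Lambda$ as in Lemma~\ref{Sector}. The rays through the $y_n$ subconverge to a curve $\gamma:[0,t]\to N$ with $\gamma(t)=y$. Let $p=\gamma(0)$. For each $u\in(0,t]$, the multi-valued graphs of Lemma~\ref{Sector} subconverge to a multi-valued graph $G_u$ through $\gamma(u)$ that is covered by limit plaques. The curve $\gamma$ is nearly radial in $G_u$, and the $G_u$ continue one another.

Let $w(u)$ be the distance from $\gamma(u)$ to the sheet of $G_u$ obtained by going once around the sector. Then $w(u)\le u$. Because limit plaques do not cross, the difference between consecutive sheets of $G_u$ either vanishes identically or has one sign. It solves a linear elliptic equation that is close to the Laplace equation. If $R$ is large, it follows that
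\[
w(u/2)\ge\tfrac34\,w(u).
\]
Indeed, otherwise we could let $R\to\infty$, normalize the differences, and apply the Harnack inequality. This would give a nonconstant positive harmonic function on the universal cover of the punctured plane, which is conformally $\CC$. (This is the sublinear growth of separation used by Colding and Minicozzi \cite{CM1}.)

Consequently $(3/4)^jw(u)\le w(2^{-j}u)\le2^{-j}u$ for all $j$, and so $w\equiv0$. Thus each $G_u$ closes up after one turn. The resulting annuli fit together to form a minimal disk punctured at $p$. At every scale up to $Rt/2$, it is close to a flat annulus centered at $p$. Its closure is therefore a stationary varifold in the ball of radius $Rt/2$ about $p$, with area ratio close to $1$. By Allard's Regularity Theorem \cite{Al}, in the ball of radius $cRt$ it is a smooth disk with $|A|\le C/(Rt)$.

A disk that crossed this one would cross it along a curve, and so would cross a limit plaque. Hence it belongs to $\FF$. The lemma follows if $R$ is large compared with $Q$.
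\end{proof}

\begin{proposition}\label{Small}
$\mu\{\rho<\delta\}=o(\delta^2)$ as $\delta\to0$.
\end{proposition}

\begin{proof}
Fix $Q$, and choose $\Lambda$ by Lemma~\ref{Heal}. Let $G_n\subset M_n$ consist of the points with $d\ge4\delta$ together with the $\Lambda$-good points with $d\ge\delta/Q$. All subsequential limits of points of $G_n$ lie in the compact set $X_\delta$. So by \eqref{Tube} and Lemma~\ref{Good},
\[
\mu\{\rho<\delta\}\le\limsup_n\mu_n(M_n\setminus G_n)\le CQ^{-2}\delta^2+o(\delta^2).
\]
Since $Q$ is arbitrary, we are done.
\end{proof}

\section{Invariance and stability}\label{Stability}

A function on $X$ is {\bf admissible} if it is bounded, Borel, and uniformly Lipschitz along leaves. It need not be continuous from leaf to leaf. On $X$, the symbols $\nabla$ and $\Div$ refer to the leaves.

If $x_n\to x$ and $d(x_n)\ge\eps$, then the plaque at $x_n$ converges smoothly to a disk in the leaf through $x$. Thus on $\{d\ge\eps\}$, the tangent planes and the curvatures of $M_n$ converge to those of the leaves.

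\begin{lemma}\label{Transfer}
Fix $\eps>0$. Let $Y_n$ be tangent vector fields and $f_n$ functions on $M_n$, all uniformly bounded and supported in $\{d\ge\eps\}$, with $\Div Y_n\le f_n$ weakly. Suppose that $Y_n\mu_n\to Y\mu$ and $f_n\mu_n\to f\mu$. Then for every admissible $\psi\ge0$,
\[
-\int Y\cdot\nabla\psi\,d\mu\le\int f\psi\,d\mu .
\]
\end{lemma}

\begin{proof}
Cover $\{d\ge\eps\}$ by $O(a)$ plaques $P_i$, with a subordinate partition of unity $\beta_i$ whose gradients are bounded in terms of $\eps$. Consider the triples
\[
(P_i,\ \beta_iY_n,\ \beta_if_n+\nabla\beta_i\cdot Y_n).
\]
They lie in a compact metrizable space if we use the smooth topology for the disks and the weak* topology of $L^\infty$ for the other entries. In each triple the divergence of the second entry is at most the third, and this condition is closed.

Along a subsequence, $a^{-1}$ times the counting measure on the triples converges to a finite measure $m$ on triples $(P,Y_P,f_P)$. The second entries sum to $Y_n$ and the third entries sum to $f_n$. Hence, as measures on $N$,
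\[
Y\mu=\int Y_P\,dA_P\,dm,\qquad f\mu=\int f_P\,dA_P\,dm .
\]
Each $P$ lies in a leaf, so $\psi$ is Lipschitz on $P$. Test the inequality $\Div Y_P\le f_P$ against $\psi$, and integrate with respect to $m$.
\end{proof}

Near any point, the disks of radius $c\delta$ centered at points of $X_\delta$ are graphs over a common disk, and any two of these graphs are disjoint or equal. We call such a compact family of graphs a {\bf flow box}.

\begin{proposition}\label{Invariance}
In each flow box, $\mu$ is an integral of the area measures of the graphs.
\end{proposition}

\begin{proof}
Let $E$ be a smooth vector field on $N$. Let $\zeta$ be $0$ where $d\le\eps$, $1$ where $d\ge2\eps$, and linear in $d$ in between. By \eqref{Tube}, $\int|\nabla\zeta|\le C\eps a$. Apply Lemma~\ref{Transfer} to $Y_n=\pm\zeta E^{\top}$ and $f_n=\Div Y_n$, and let $\eps\to0$. This gives
\[
\int\Div(\psi E^{\top})\,d\mu=0
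\]
for every admissible $\psi$. Take $\psi$ to be a smooth cutoff times the indicator function of a Borel set of graphs in the box. It follows that the conditional measure on almost every graph annihilates the divergences of compactly supported vector fields. It is therefore a multiple of area.
\end{proof}

Thus $\mu$ comes from a holonomy invariant transverse measure $\tau$. We use this in the standard form of the mass transport formula (see \cite{Co}). If $Z\subset X$ is a Borel set that meets each leaf in a countable set, and if $F\ge0$ is a Borel function of pairs of points in the same leaf, then
\begin{equation}\label{Transport}
\int_Z\int_{L_z}F(z,x)\,dA(x)\,d\tau(z)=\int\sum_{z\in Z\cap L_x}F(z,x)\,d\mu(x).
\end{equation}
Here $L_x$ is the leaf through $x$.

Let $q=|A|^2+\Ric(\nu,\nu)$, where $\nu$ is a unit normal.

\begin{proposition}\label{Stable}
If $\phi$ is admissible and vanishes outside some $X_\delta$, then
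\[
\int q\phi^2\,d\mu\le\int|\nabla\phi|^2\,d\mu .
\]
\end{proposition}

\begin{proof}
The idea is that the gap between adjacent sheets is almost a Jacobi field. We first enlarge $H$ so that the adjacent sheet is regular.

Fix a small $\eps>0$, and let $b$ be a constant much smaller than the constant $c$ in the definition of a plaque. Call $x\in M$ a {\bf foot} of $h\in H$ if $d(x)\ge\eps$ and $h$ lies on a normal geodesic from $x$ at distance at most $2b\eps$. The $\eps$-plaques at the feet of $h$ are disjoint and pass close to $h$. So they contain ordered graphs over a common disk of radius much greater than $b\eps$. Add to $H$ the nearest foot above $h$ and the nearest foot below $h$, when they exist. Doing this for each $h$ gives a set $H'$ with $\#H'\le3\,\#H$. Let $d'$ be the distance to $H'$, and let $\sigma=a^{-1/2}$.

Suppose that $d'(x)\ge4\eps$, and that a normal geodesic from $x$ first returns to $M$ at a point $y$ within distance $2\sigma$. We claim that $d(y)\ge b\eps$ if $n$ is large. If not, then $y$ is joined to some $h\in H$ by a path in $M$ of length less than $b\eps$. This $h$ has a foot on the plaque at $x$, and that foot is not in $H'$. So the plaque at some other foot separates $h$ from the plaque at $x$. The path from $h$ to $y$ cannot meet this other plaque, since $d\ge\eps$ at its center. Hence the other plaque separates $x$ from $y$. This contradicts the choice of $y$, and the claim follows.

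On $\{d'\ge4\eps\}$, let $w$ be the smaller of $\sigma$ and the distance along either normal geodesic to the next point of $M$. By the claim, that next point lies on a plaque, which is a normal graph over a disk about $x$ of radius independent of $n$. The graphing function is positive and tends to $0$. By the Harnack inequality and the Schauder estimates, it satisfies the Jacobi equation up to an error $o(1)$ times itself, and its logarithm has bounded gradient. Locally $w$ is the minimum of $\sigma$ and at most two such functions. So $v=\log w$ satisfies $|\nabla v|\le C_\eps$ and, weakly,
\[
\Delta v+|\nabla v|^2+q\le o(1)+C_\eps\mathbf 1_{\{w=\sigma\}} .
\]
The normal segments of length $\sigma/4$ from the points of $\{w=\sigma\}$ are disjoint. Hence that set has area at most $C/\sigma=o(a)$.

Let $\zeta$ be $0$ where $d'\le4\eps$, $1$ where $d'\ge\sqrt\eps$, and linear in $\log d'$ in between. By \eqref{Tube} applied to $H'$,
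\[
\int|\nabla\zeta|^2\le Ca/|\log\eps|,\qquad \int(1-\zeta^2)\le C\eps a .
\]
For $0<\eta<1$, the field $Y_n=\zeta^2\nabla v$ satisfies
\[
\Div Y_n\le-(1-\eta)|Y_n|^2-\zeta^2q+\eta^{-1}|\nabla\zeta|^2+e_n ,
\]
where the $e_n$ are uniformly bounded, vanish where $d'<4\eps$, and have $\int|e_n|=o(a)$.

Pass to a further subsequence so that $Y_n\mu_n\to Y\mu$ and $\zeta^2\mu_n\to\bar\zeta\mu$. By convexity, any limit of $|Y_n|^2\mu_n$ is at least $|Y|^2\mu$. Lemma~\ref{Transfer} with $\psi=\phi^2$ gives
\begin{align*}
\int\bar\zeta q\phi^2\,d\mu
&\le\int\big(2\phi\,Y\cdot\nabla\phi-(1-\eta)|Y|^2\phi^2\big)\,d\mu+\frac{C\sup\phi^2}{\eta|\log\eps|}\\
&\le\frac1{1-\eta}\int|\nabla\phi|^2\,d\mu+\frac{C\sup\phi^2}{\eta|\log\eps|}.
\end{align*}
As $\eps\to0$, we have $\bar\zeta\to1$ in $L^1(\mu)$, and $q$ is bounded on $X_\delta$. Let $\eps\to0$ and then $\eta\to0$.
\end{proof}

\begin{corollary}\label{Leafwise}
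For $\mu$-almost every $x$, the leaf $L_x$ is stable.
\end{corollary}

\begin{proof}
Suppose not. Then there is a $\delta>0$ and a Borel subset $Z$ of a transversal of one flow box, with $\tau(Z)>0$, that has the following property. For each $z\in Z$ there is a function $\psi_z$ on the universal cover of $L_z$, depending measurably on $z$, such that:
\begin{itemize}
\item $\int q\psi_z^2>\int|\nabla\psi_z|^2$;
\item $\psi_z$ has Lipschitz constant at most $1/\delta$;
\item each point of its compact support is joined to the base point by a path in $X_\delta$ of length at most $1/\delta$.
\end{itemize}
Let $\phi(x)^2$ be the sum of $\psi_z(\tilde x)^2$ over all $z\in Z\cap L_x$ and all lifts $\tilde x$ of $x$. The number of nonzero terms is bounded, so $\phi$ is admissible. Also $|\nabla\phi|^2\le\sum|\nabla\psi_z|^2$. By \eqref{Transport}, $\phi$ violates Proposition~\ref{Stable}.
\end{proof}

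\section{Results}\label{Results}

Proposition~\ref{Small} says that few sheets come near the singularities of the leaves. That alone does not make the leaves complete, since a few sheets at a small scale could spread out into many sheets at a large scale. Stability prevents this. The following argument adapts the area estimate for stable disks of Pogorelov \cite{Po} and Colding--Minicozzi \cite{CM02}.

\begin{proposition}\label{Complete}
For $\mu$-almost every $x$, the ball of radius $1/4$ about $x$ in $L_x$ is relatively compact in $L_x$.
\end{proposition}

\begin{proof}
Let $\delta$ be small and put $m=\delta^{-2}\mu\{\rho\le4\delta\}$. By Proposition~\ref{Small}, $m\to0$ as $\delta\to0$.

Choose a Borel set $Z\subset\{\rho=3\delta\}$ that is $\delta$-separated along leaves, and such that every point of $\{\rho=3\delta\}$ is within leafwise distance $\delta$ of $Z$. Such a set is built by going through finitely many small flow boxes and selecting at most one point from each graph. The disks of radius $\delta/2$ about the points of $Z$ are disjoint, have area at least $c\delta^2$, and lie in $\{\rho\le4\delta\}$. So by \eqref{Transport},
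\[
\tau(Z)\le Cm .
\]

Let $D$ be the leafwise distance to $Z$, and put $t=1/2$. Suppose that $\rho(x)>3\delta$ and $D(x)<t$. The distance from $x$ to $\{\rho\le3\delta\}$ is at least $D(x)-\delta$. Hence the closed ball of radius $D(x)$ about $x$ lies in $X_{2\delta}$ and is compact. So $x$ is joined to $Z$ by a minimizing geodesic in $X_{2\delta}$. Let $\Omega$ be the union of all such geodesics.

These geodesics give polar coordinates on almost all of $\Omega$, and \eqref{Jacobi} holds along each of them. Integrating \eqref{Jacobi} and using \eqref{Transport}, we get
\begin{equation}\label{Growth}
\mu(\Omega)\le\pi t^2\tau(Z)+\tfrac12\int_\Omega\big(1+\tfrac12|A|^2\big)(t-D)^2\,d\mu .
\end{equation}

Let $\zeta$ be $0$ where $\rho\le3\delta$, $1$ where $\rho\ge4\delta$, and linear in $\rho$ in between. The function $\phi=\zeta\cdot(t-D)_+$ is admissible and vanishes outside $\Omega$. Since $\Ric\ge-2$, Proposition~\ref{Stable} gives
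\[
\int|A|^2\phi^2\,d\mu\le\int(|\nabla\phi|^2+2\phi^2)\,d\mu\le(2+2t^2)\,\mu(\Omega)+Cm .
\]
On the part of $\Omega$ where $\zeta<1$, we have $2\delta\le\rho\le4\delta$ and hence $|A|\le1/(2\delta)$. That part contributes at most $Cm$ to the integral in \eqref{Growth}. Therefore
\[
\mu(\Omega)\le\big(\tfrac12+t^2\big)\,\mu(\Omega)+Cm=\tfrac34\,\mu(\Omega)+Cm ,
\]
and so $\mu(\Omega)\to0$ as $\delta\to0$.

If the ball of radius $1/4$ about $x\in X$ is not relatively compact in $L_x$, then the infimum of $\rho$ on that ball is $0$. Hence $x\in\Omega$ for all small $\delta$. The set of such $x$ has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Schoen's estimate \cite{Sc} bounds $|A|$ on the inner half of any two-sided, stable, relatively compact geodesic disk in a minimal surface, in terms of $N$ and the radius. By Corollary~\ref{Leafwise} and Proposition~\ref{Complete}, there is therefore a $c>0$ such that $\rho\ge c$ almost everywhere. Since $X_c$ is compact, $\LL=\spt\mu$ lies in $X_c$. By Proposition~\ref{Invariance}, $\LL$ meets each flow box in a union of graphs. Thus $(\LL,\mu)$ is a measured minimal lamination.

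The stable leaves are dense in $\LL$, and stability passes to smooth limits. This proves (2).

By \eqref{Tube}, all but a fraction $C\eps^2$ of the area of $M_n$ lies in $\{d\ge\eps\}$. There the tangent planes and the curvatures converge to those of the leaves. This proves (1), and it shows that
\[
\int|A|^2\,d\mu\le\liminf_n\int|A|^2\,d\mu_n .
\]
Now $K$ is the ambient sectional curvature of the tangent plane minus $\frac12|A|^2$. So (3) follows from (1) and the Gauss--Bonnet Theorem.
\end{proof}

To deduce Theorem~\ref{AreaBound}, we use the following result of Candel \cite{Ca}:

\begin{theorem}\label{Candel}
Let $\LL$ be a compact oriented lamination by Riemannian surfaces. If the universal cover of every leaf is conformally the disk, then $\int K\,d\mu<0$ for every probability measure $\mu$ that comes from an invariant transverse measure.
\end{theorem}

(Orientability can always be arranged by passing to a double cover of the lamination.)

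\begin{proof}[Proof of Theorem~\ref{AreaBound}]
Suppose that there are connected surfaces $M_n$ for which $\area(M_n)/(1+\genus(M_n))\to\infty$. Then $\area(M_n)\to\infty$ and $\chi(M_n)/\area(M_n)\to0$. Theorem~\ref{Main} gives a lamination with stable leaves and $\int K\,d\mu\ge0$. By Theorem~\ref{Candel}, alternative (2) holds.

Otherwise $\area(M)\le C(1+\genus(M))$ for all $M$. The bound on $\int|A|^2$ then follows from the Gauss--Bonnet Theorem. Ejiri and Micallef \cite{EM} proved that a closed orientable minimal surface immersed in $N$ has index at most $C(1+\area+\genus)$. Applying this to $M$ or to its orientable double cover completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Scalar}]
In a $3$-manifold of uniformly positive scalar curvature, every complete, simply connected, stable minimal surface is a sphere \cite{GL,SY}. This gives the first assertion. If the second failed, there would be a sequence satisfying the hypotheses of Theorem~\ref{Main}, and its limit would have a leaf.
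\end{proof}

\begin{proof}[Proof of Theorem~\ref{Contact}]
Let $N_k$ be the quotient of $\Sph^3\subset\CC^2$ by the scalar action of the $2k$-th roots of unity. The Hopf map induces a Riemannian submersion from $N_k$ to a round sphere of area $\pi$.

Let $P$ be a homogeneous polynomial of degree $k$ on $\CC^2$ with $k$ distinct zeros on that sphere. The surface $\{\operatorname{Re}P=0\}$ descends to a surface in $N_k$ that contains the $k$ fibers over the zeros and meets every other fiber once. It is a sphere with $k$ crosscaps, and it represents the nonzero class in $H_2(N_k;\ZZ_2)$. By the Cauchy--Riemann equations, its area is the following integral over the base:
\[
\int\sqrt{1+k^{-2}|\nabla\log|P||^2}\,.
\]
Choose the zeros so that they equidistribute as $k\to\infty$. Then the uniformly bounded measures $k^{-1}\Delta\log|P|$ tend weakly to $0$. Hence $k^{-1}\nabla\log|P|\to0$ in $L^1$, and the area is $\pi+o(1)$.

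Now minimize area in the isotopy class. By Meeks--Simon--Yau \cite[Theorem 1 and Remark 3.27]{MSY}, a minimizing sequence converges to a union of disjoint embedded minimal surfaces with multiplicities. After compressions and the removal of components of negligible area, its terms are isotopic to unions of copies of those surfaces and of boundaries of their tubular neighborhoods. So one of the minimal surfaces, $\Sigma_k$, represents the nonzero class and satisfies
\[
\chi(\Sigma_k)\ge2-k,\qquad \area(\Sigma_k)\le\pi+o(1).
\]
By Bredon--Wood \cite{BW}, no connected surface in that class has Euler characteristic greater than $2-k$. Thus $\chi(\Sigma_k)=2-k$.

The surface $\Sigma_k$ meets every fiber. So if $\xi$ is the unit field tangent to the fibers, then
\[
\pi\le\int_{\Sigma_k}|\nu\cdot\xi|\le\area(\Sigma_k)\le\pi+o(1).
\]
It follows that the tangent planes converge in measure to the contact planes $\xi^\perp$, and that the projection of the area measure converges to the area measure of the base.

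Let $M_k$ be the preimage of $\Sigma_k$ in $\Sph^3$. It is connected, since any two closed minimal surfaces in $\Sph^3$ intersect. Its Euler characteristic is $2k(2-k)$, so its genus is $(k-1)^2$. Its area is $2k\area(\Sigma_k)$. Any limit of the normalized area measures is invariant under the Hopf action and has uniform projection, so it is normalized volume.
\end{proof}

\begin{remark}
Theorem~\ref{Main} fails for immersed surfaces: the finite covers of the Clifford torus satisfy its other hypotheses. Embeddedness was used to define the leaves, to close up the multi-valued graphs in Lemma~\ref{Heal}, and to produce the gap function in Proposition~\ref{Stable}. The surfaces need not be connected, and neither they nor $N$ need be orientable.
\end{remark}

\end{document}
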